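\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\parskip=\smallskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{On level spacings for generic flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge 3$, the spectrum of a Haar-random flat torus is shown to have Poisson local statistics, with convergence in probability. In particular, the level spacing distribution tends to the exponential law. The proof is ergodic-theoretic and gives no rate.
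\end{abstract}
\maketitle

\section{Introduction and statements}

Berry and Tabor \cite{BT} conjectured that the eigenvalues of a generic integrable system are locally distributed like a Poisson process. For a flat torus, these eigenvalues are the values of a positive definite quadratic form at integer points. Sarnak \cite{S} verified the predicted pair correlation for almost all binary forms, and VanderKam \cite{V} obtained the correlations of order at most $n/2$ for almost all forms in $n$ variables. Generic diagonal forms were treated by Bourgain \cite{B} and by Blomer and Li \cite{BL}. Pair correlation under Diophantine conditions is established in \cite{EMM} and \cite{KMW}. An averaged triple correlation for binary forms is found in \cite{ABR}, where it is used to produce gaps of $2.006$ times the mean spacing.

In a given dimension, these results control finitely many correlations. That determines neither the spacing distribution nor whether the gaps are unbounded. The full Poisson law is known for the low eigenvalues when the dimension tends to infinity \cite{So,Ki}, and for lattice points near random curves depending on infinitely many parameters \cite{Si,Mj}. Here we prove it for flat tori of any fixed dimension $n\ge3$.

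Let $\Delta\subset\R^n$ be a lattice of covolume one. Let $\lambda_1\le\lambda_2\le\cdots$ be the numbers
\[
\tfrac12\operatorname{vol}\{y\in\R^n:|y|\le|x|\},\qquad x\in(\Delta\setminus\{0\})/\pm .
\]
This is the spectrum of $\R^n/\Delta^*$, with the trivial multiplicity removed and unfolded to mean spacing one. For disjoint bounded intervals $I_1,\dots,I_r$ and integers $k_i\ge0$, put
\[
E_T(\Delta)=\frac1T\Big|\big\{M\in[0,T]:\ \#\{j:\lambda_j-M\in I_i\}=k_i\text{ for } 1\le i\le r\big\}\Big| .
\]

\begin{theorem}\label{t1}
Let $n\ge3$ and let $\Delta$ be Haar distributed on $SL_n(\Z)\backslash SL_n(\R)$. Then, in probability,
\begin{equation}\label{main}
E_T(\Delta)\longrightarrow\prod_{i=1}^r e^{-|I_i|}\frac{|I_i|^{k_i}}{k_i!}\qquad(T\to\infty),
\end{equation}
and for every $s>0$
\begin{equation}\label{gaps}
\frac1N\#\{j\le N:\lambda_{j+1}-\lambda_j>s\}\longrightarrow e^{-s}\qquad(N\to\infty).
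\end{equation}
\end{theorem}

Hence there is a fixed sequence of $N$ along which \eqref{gaps} holds for almost every $\Delta$ and all $s$. In particular, almost every flat torus of dimension $n\ge3$ has $\limsup(\lambda_{j+1}-\lambda_j)=\infty$. We do not obtain almost sure convergence along all $N$, and the argument covers neither $n=2$ nor the diagonal family of \cite{B}.

Our second result is the rigidity statement behind Theorem \ref{t1}. As the lattice varies, a given vector reaches a given energy along a hypersurface in the space of lattices. On the scale of the mean spacing, these hypersurfaces look like hyperplanes. We vary the lattice in both real and $2$-adic directions.

Let $W_0$ be the space of quadratic forms restricted to the unit sphere, regarded as functions on $\mathbb P=\mathbb P^{n-1}(\R)$. It contains the constants. Put
\[
\T=\Q_2/\Z_2,\quad U=\T^{n-1},\quad G=W_0\times U,\quad S=\R\times\T,\quad K=SO(n)\times SL_{n-1}(\Z_2).
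\]
The group $K$ acts on $G$ by automorphisms. Represent $\mathbb M=\mathbb P^{n-2}(\Q_2)$ by the primitive vectors $m\in\Z_2^{n-1}$ whose first unit coordinate is $1$. A \emph{direction} $\mu=(\theta,m)\in\mathbb P\times\mathbb M$ is the surjection $(a,h)\mapsto(a(\theta),h\cdot m)$ from $G$ to $S$; its kernel is denoted $H_\mu$. A \emph{hyperplane} $x=(\mu,p,t)$ is the coset $\{g:\mu(g)+(p,t)=0\}$, and $g\in G$ acts on it by adding $\mu(g)$ to $(p,t)$.

Call a $G$-stationary point process of hyperplanes \emph{regular} if its intensity is absolutely continuous, its counts in compact sets have finite second moment, and almost surely distinct members have distinct $\theta$ and distinct $m$.

\begin{theorem}\label{t2}
Let $n\ge3$ and let $\xi$ be a regular process whose members carry colours from a finite set. Suppose that its law is $G$-ergodic and $K$-invariant, and that
\begin{equation}\tag{E}
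\begin{gathered}
\text{every $K\ltimes G$-invariant measurable function $\chi(\xi,x)$, $x\in\xi$,}\\
\text{is almost surely a function of the colour of $x$.}
\end{gathered}
\end{equation}
Attach to each colour a finite subgroup of $\T$, and let $\T_x$ be the one attached to $x$. Then $\{p_x: x\in\xi,\ t_x\in\T_x\}$ is a homogeneous Poisson process.
\end{theorem}

The proof is by contradiction. A non-Poisson process has a factor of polynomial complexity, which we find by a variational argument. The self-joinings of this factor near the diagonal come from a locally compact group, and (E) reduces that group to a vector space. A shearing argument then shows that typical configurations are affine images of one another, which a counting argument excludes.

Several ideas are borrowed. The factorization of low moments of stationary flat processes goes back to Davidson, Krickeberg, Papangelou and Kallenberg; see \cite{K1}. Kallenberg's lattice example \cite{K2} shows that stationarity alone does not force the Poisson law. Our measure of complexity is the slow entropy of \cite{KT}. The construction of a group from joinings follows Veech and del Junco--Rudolph \cite{JR}, the passage from polynomial growth to a Lie group is in the spirit of \cite{Gr}, and the shearing argument is modelled on Ratner's \cite{R}. A related rigidity problem for point processes is studied in \cite{FM}.

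\section{Preliminaries}

We shall eventually have to enlarge $W_0$, so this section allows a more general geometry. Let $\Theta$ be a finite disjoint union of compact connected analytic manifolds $\Theta_c$, with a submersion $\theta:\Theta\to\mathbb P$. Let $W\supset W_0$ be a finite-dimensional space of analytic functions on $\Theta$ which embeds each $\Theta_c$ in $W^*$. Now $G=W\times U$ and $\mu=(\vt,m)\in\Theta\times\mathbb M$. Hyperplanes are \emph{parallel} if their directions define the same homomorphism. The reference measure $d\mu$ is, on each $\Theta_c\times\mathbb M$, the product of a smooth volume and a locally constant density on $\mathbb M$.

We write $\tau_s$ for the action of the constant function $s\in W$, and $B_L$ for the Euclidean ball of radius $L$ in $W$. For $Q$ a power of $2$, let $U_Q$ be the $Q$-torsion of $U$.

\subsection*{Fields}
Let $(\Omega,P)$ be an ergodic $G$-space. A \emph{field} is a measurable function $v(\omega,\mu)$ such that $v(g\omega,\mu)=v(\omega,\mu)$ for $g\in H_\mu$, and which, on some ergodic extension of $\Omega$, is supported on the directions of countably many regular processes. Its \emph{profile} in the direction $\mu$ is the function $\mu(g)\mapsto v(g\omega,\mu)$ on $S$. Put
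\[
\Sigma v=\sum_\mu v(\omega,\mu),\qquad \bar v=\E\,\Sigma v,\qquad \|v\|_p^p=\E\,\Sigma|v|^p,\qquad\langle v,v'\rangle=\E\,\Sigma(vv').
\]
The symbol $\sum^*$ denotes summation over distinct directions.

\begin{lemma}\label{product}
{\rm(a)} In a joining of two regular processes, hyperplanes with the same $\theta$ are almost surely parallel.

{\rm(b)} If $\|v\|_1<\infty$, the ergodic averages of $\Sigma v$ along $\tau$ converge to $\bar v$.

{\rm(c)} For integrable fields and $k\le4$,
\begin{equation}\label{prod}
\E\,{\sum}^*v_1(\mu_1)\cdots v_k(\mu_k)=\bar v_1\cdots\bar v_k .
\end{equation}
The same holds for any $k$ if $v_i$ is supported over a compact set $I_i\subset\Theta$ and every tuple in $I_1\times\dots\times I_k$ is linearly independent in $W^*$.
\end{lemma}

\begin{proof}
(a) A hyperplane $x$ has at most one partner $x'$ with the same $\theta$. So the intensity of such pairs is finite over compact sets of $x$. On the non-parallel pairs, $H_{\mu_x}$ fixes $x$ and translates $x'$ through an unbounded group. Hence this part of the intensity vanishes.

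(b) We may assume that $v$ is bounded and supported on the members of one regular process which lie in a compact set. For two such directions, the map $(\mu,\nu):G\to S^2$ is onto. By stationarity, the off-diagonal part of $\E[\Sigma v\cdot\Sigma v\circ g]$ is therefore independent of $g$. The diagonal part tends to $0$ along $g\tau_s$. So the limit $Z$ of the averages satisfies $\E[Z\cdot Z\circ g]=\E Z^2$. It is thus invariant, hence constant.

(c) In the linearly independent case, let $\varrho_{\vt_1,\dots,\vt_k}$ be the density of $(a(\vt_i))_{i\le k}$ for $a$ uniform in $B_1$. Then
\begin{equation}\label{riemann}
\frac1{|B_L|}\int_{B_L}\prod_i\Sigma v_i(a\omega)\,da=\int_{\R^k}\sum_{\mu_1,\dots,\mu_k}\prod_iv_i(\tau_{Ls_i}\omega,\mu_i)\,\varrho_{\vt_1,\dots,\vt_k}(s)\,ds .
\end{equation}
By (b), the measures $\sum_\mu v_i(\tau_{Ls}\omega,\mu)\delta_\mu\,ds$ converge vaguely to their expectations. So \eqref{riemann} tends to $\prod\bar v_i$, and for $v_i\ge0$ the ergodic theorem gives \eqref{prod}.

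Three distinct points of $\mathbb P$ impose independent conditions on quadrics, so the case $k\le3$ follows by exhaustion. Four distinct points do so unless they are collinear. By the case $k=3$, collinear triples almost surely do not occur.
\end{proof}

We record some consequences. First,
\begin{equation}\label{cov}
\operatorname{Cov}(\Sigma v,\Sigma v')=\langle v,v'\rangle .
\end{equation}
If $|v|,|v'|\le1$ have bounded $L^1$-norms, expanding by \eqref{prod} gives $|\operatorname{Cov}((\Sigma v)^2,(\Sigma v')^2)|\lesssim\langle|v|,|v'|\rangle$. Hence
\begin{equation}\label{var}
\operatorname{Var}\Big(\frac1L\int_0^L(\Sigma v)^2\circ\tau_s\,ds\Big)\lesssim\Big\|\frac1L\int_0^L|v|\circ\tau_s\,ds\Big\|_2^2 .
\end{equation}

By \eqref{cov}, the square-integrable fields form a separable Hilbert lattice. We write it as $L^2(\cP)$. Here $\cP=\cP(\Omega)$ is the $\sigma$-finite space of $H_\mu$-ergodic components of pairs $(\omega,\mu)$, with $\mu$ in a countable $G$-invariant random set $\cD(\Omega)$. For a factor $\cA$ we have $\cD(\cA)\subset\cD(\Omega)$.

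Let $v^1,v^2,\dots$ be copies of $v$ that are conditionally independent over $\cA$. Applying \eqref{cov} in each ergodic component, we see that $\frac1N\sum_{i\le N}v^i$ converges in $L^2$. The limit $v_\cA$ is unchanged by permuting the copies, so it is a field on $\cA$. It satisfies
\begin{equation}\label{cond}
\E[\Sigma v\,|\,\cA]=\Sigma v_\cA+\text{const},\qquad\langle v,v'\rangle=\langle v_\cA,v'\rangle\quad\text{for fields $v'$ on $\cA$.}
\end{equation}
In particular, $v$ is measurable with respect to the factor generated by $\Sigma v$. By \eqref{cov}, \eqref{cond} and the Riesz theorem, each $F\in L^2(\Omega)$ determines a field $y$ on $\Omega$ with $\|y\|_2\le\|F\|_2$ and
\begin{equation}\label{riesz}
\operatorname{Cov}(F,\Sigma v)=\langle y,v\rangle\quad\text{for all fields $v$ on all ergodic extensions of $\Omega$.}
\end{equation}

\subsection*{Large windows}
Let $\zeta$ be a regular process on $\Omega$, with direction intensity $d\mu$. Its members may carry labels in a Polish space, which are unchanged by $G$. Realize $\Omega$ in a Polish $G$-space by recording $\zeta$ and countably many functions $g\mapsto F(g\omega)$ in $L^2_{\rm loc}$. The ergodic theorems, with those of Egorov and Lusin, provide compact sets $\Omega_Q$ with $P(\Omega_Q)\to1$ and the following properties.
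\begin{itemize}
\item As $L\to\infty$, uniformly in $\omega\in\Omega_Q$, the empirical measure of $\omega$ over $B_L$ tends to its $W$-ergodic component $P_\omega$, which is continuous in $\omega$. Also, the labelled points $(\mu,p/L,t)$ equidistribute as in Lemma \ref{product}(b).
\item As $Q\to\infty$, uniformly in $\omega\in\Omega_Q$, the average of $P_\omega$ over $U_Q$ tends to $P$.
\end{itemize}
In both statements we include convergence of the second moments of the local counts and of the recorded functions. A family $\omega_{Q,L}\in\Omega_Q$ is called \emph{typical}. Limits are always taken along subsequences, first in $L$ and then in $Q$.

Take two typical families $\omega,\omega'$. Choose $g=(a,h)$ uniformly in $B_L\times U_Q$, and give it the macroscopic position
\[
b=(a/L,\ Qh\bmod Q),
\]
which in the limit is uniform in $\cB=B_1\times\Z_2^{n-1}$. The limit law of $(b,g\omega,g\omega')$ is $G$-invariant. Each of its ergodic components consists of a point $b$ and an ergodic self-joining of $\Omega$.

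The \emph{matching measure} of an ergodic self-joining is the intensity of parallel pairs $x\in\zeta$, $x'\in\zeta'$ that belong to the same $\Theta_c$ and have $t_x=0$, $p_x\in[0,1]$. We regard it as a measure in $\mu$, the two labels, and the \emph{displacement} $(p_{x'}-p_x,t_{x'}-t_x)$. Finally, let
\[
\ell(b,\mu)=\{(a',h')\in\cB:\ a'(\vt)=a(\vt),\ h'\cdot m=h\cdot m\},\qquad b=(a,h),
\]
be the macroscopic hyperplane through $b$ with direction $\mu$.

\begin{lemma}\label{ridge}
The matching measure of the ergodic component depends only on $b$. More precisely, there are measures $\nu_\ell$ on triples consisting of two labels and a map $\delta:\ell\to S$, such that the matching measure at $b$ is the image of $d\mu\,\nu_{\ell(b,\mu)}$ under $\delta\mapsto\delta(b)$. The maps have the form
\begin{equation}\label{delta}
\delta(a,h)=\big(\delta_0+\beta(a),\ \delta_1(h)\big),\qquad\beta\in T_\vt\Theta\subset W^*,\quad\delta_1\text{ continuous and affine.}
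\end{equation}

The conclusion remains true when the second family is not typical, provided that it has limit law $P$ (with the moments) and consists of $q$ pieces, each of which behaves for fixed $Q$ and $L\to\infty$ like a part of a typical family. Here $q$ is independent of $Q$.
\end{lemma}

\begin{proof}
Let $\phi$ be a continuous compactly supported function of direction, labels and displacement, and let $\varphi$ be a bump function of integral one. The integral of $\phi$ against the matching measure is the mean of
\[
Z=\sum\varphi(p_x)1_{t_x=0}\,\phi(x,x'),
\]
summed over parallel pairs. Before passing to the limit, we sum instead over pairs in the same $\Theta_c$ with $|\vt-\vt'|\le\eta'$, and let $\eta'\to0$ at the end. For $A$ a power of $2$, call a pair \emph{$A$-tight} if
\[
|\vt-\vt'|\le A/L,\quad|p-p'|\le A,\quad m\equiv m'\ (\mathrm{mod}\ Q/A),\quad A(t-t')=0 .
\]

We first show that only tight pairs matter in the window average of $|Z|$. Fix $Q$ and $\eta<\eta'$, and let $L\to\infty$.

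Pairs with $|\vt-\vt'|\in[\eta,\eta']$ contribute $O(\eta')$, by the computation \eqref{riemann}.

If $|\vt-\vt'|\in[A/L,\eta]$, the real displacement has gradient $\gtrsim A/L$ along $x$. The part of $x$ over $B_L$ where it is $O(1)$ therefore has measure $O(1/A)$ times that of the part over $B_{2L}$ where it is at most $A$. As $\eta\to0$, the latter parts cover $x$ with multiplicity at most $q$, up to an error that vanishes on average, since each piece has distinct directions in the limit. So these pairs contribute $O(q/A)$.

Among the remaining pairs, each $x$ has asymptotically at most $q$ partners, for the same reason. If $m\not\equiv m'$ modulo $Q/A$, the $\T$-displacement is uniformly distributed along $x$ over more than $A$ values. These pairs again contribute $O(q/A)$. All other contributing pairs are $CA$-tight.

Give each $A$-tight pair the mass $1/(LQ)$. Record its macroscopic hyperplane, its labels, and its displacement as a function on that hyperplane. The resulting measures have a weak limit, carried by maps of the form \eqref{delta}, whose marginal in $\ell$ has bounded density. Disintegrating over $\ell$ and letting $A\to\infty$ defines $\nu_\ell$.

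Let $z(b)$ be the value asserted for the integral of $\phi$, and let $\rho$ be the true value in the ergodic component. Averaging $Z$ against functions of $b$ gives $\E[\rho\,|\,b]=z(b)$. Let $Z_i,z_i,\rho_i$ $(i=1,2)$ be the same quantities restricted to two sets of directions that are separated both in $\theta$ and in $m$. The window average of $Z_1Z_2$ is a Riemann sum over transversal intersections, as in \eqref{riemann}, and tends to $\int z_1z_2$. (For uniform integrability, keep at most one partner of each $x$; then $Z_i$ is dominated by a local count of $\zeta$.) By \eqref{prod}, the same limit equals $\E\rho_1\rho_2$.

Sum over the pairs of cells of a fine partition. The omitted pairs are negligible, because $\rho_i$ and $z_i$ are bounded by a constant times the measure of the cell. We obtain $\E\rho^2=\int z^2$, and hence $\rho=z(b)$.
\end{proof}

\begin{lemma}\label{sections}
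For every $\ve>0$ there is $\ve'>0$ with the following property. If $\cB'\subset\cB$ has measure less than $\ve'$, then for every $b\in\cB$, and for all $\mu$ outside a set of measure $\ve$, less than one third of $\ell(b,\mu)$ lies in $\cB'$.
\end{lemma}

\begin{proof}
Discard the directions for which the real section of $B_1$ has very small radius. Their measure is small uniformly in $b$. The mixture of the uniform measures on the remaining $\ell(b,\mu)$ is dominated by a constant times a translate of one fixed finite measure, namely the mixture of the central sections of $B_2\times\Z_2^{n-1}$.

This fixed measure is absolutely continuous. In the real factor, the map $(\vt,a)\mapsto a$ on $\{a(\vt)=0\}$ is almost everywhere a submersion. In the $2$-adic factor, the measure is dominated by an $SL_{n-1}(\Z_2)$-invariant measure which, since $n\ge3$, gives no mass to $0$.
\end{proof}

\subsection*{Growth}
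For a square-integrable $F:\Omega\to\R^k$, let $d^F_{Q,L}(\omega,\omega')$ be the quadratic mean of $F(g\omega)-F(g\omega')$ over $g\in B_L\times U_Q$. Let $N(F,\ve,Q,L)$ be the least number of sets of $d^F_{Q,L}$-diameter at most $\ve$ whose union has measure at least $1-\ve$. Put
\[
\kappa(F,\ve)=\limsup_{Q\to\infty}\limsup_{L\to\infty}\frac{\log N(F,\ve,Q,L)}{\log L}.
\]
The \emph{growth} $\kappa(\cA)$ of a factor is the supremum over all $\ve$ and all $\cA$-measurable $F$. It suffices to let $F$ run through finite tuples from a generating family, because any other function is $L^2$-close to a Lipschitz function of finitely many translates of these. The join of two factors of finite growth has finite growth.

\section{Proof of Theorem \ref{t1}}

We assume Theorem \ref{t2}. Let $\Delta_2=\Z[\frac12]^ng\subset\R^n\times\Q_2^n$, where $g$ is Haar distributed on $SL_n(\Z[\frac12])\backslash SL_n(\R\times\Q_2)$. The points of $\Delta_2$ lying over $\Z_2^n$ project to a Haar-random lattice $\Delta\subset\R^n$. Choose $M$ uniformly in $[0,T]$, and fix $R\geq1$.

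Consider the pairs $\pm(x,y)\in\Delta_2$, with $y=(y_1,y')\in\Q_2\times\Q_2^{n-1}$, such that
\begin{itemize}
\item $(x,y)$ is $k$ times a primitive vector, with $k\le R$ odd;
\item $y'=2^e\epsilon m$, with $0\le e\le R$, $\epsilon\in\Z_2^\times$ and $m\in\mathbb M$.
\end{itemize}
To each pair we attach the hyperplane of colour $(e,k)$ with this $m$ and
\[
\theta=[x],\qquad p=\tfrac12\operatorname{vol}\{|\cdot|\le|x|\}-M,\qquad t=y_1/(2^e\epsilon)\bmod\Z_2 .
\]
Note that $x\in\Delta$ exactly when $2^et=0$. Let $\xi$ be a limit in law of this process along some sequence $T\to\infty$.

The law of $\xi$ is invariant under $K$, and under $U$, which acts by $y_1\mapsto y_1+h\cdot y'$. If $a\in W_0$ has traceless matrix $A$, then $x\mapsto x\exp(A/(nM))$ changes $p$ by $a(\theta)+o(1)$. The average over $M$ gives invariance under $\tau$. So $\xi$ is $G$-stationary.

By the formulas of Siegel and Rogers (see \cite{H}), the mean of a sum over nonzero vectors of $\Delta_2$, or over linearly independent pairs, is the corresponding Haar integral. Two proportional vectors as above have their ratio in a finite set. For large $M$ they therefore cannot both have bounded $p$, unless the ratio is $\pm1$. Hence the limit exists along subsequences and is regular.

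To study its ergodic components, we use uniform decay of matrix coefficients. Let $\mathsf S$ be $SL_n$ or the stabilizer $SL_{n-1}\ltimes\mathbb G_a^{n-1}$ of a vector, and fix a compact open subgroup of $\mathsf S(\Q_2)$. Consider the unit vectors of mean zero in $L^2\big(\mathsf S(\Z[\frac12])\backslash\mathsf S(\R\times\Q_2)\big)$ that are fixed by this subgroup. Their matrix coefficients tend to $0$ uniformly at infinity in the $\Q_2$-points of a Levi factor. When that factor has rank at least two, this is \cite{O}. For $SL_2\ltimes\mathbb G_a^2$, it follows from \cite{GJ} for the functions coming from $SL_2$ (see \cite{COU}). The orthogonal complement has no $\Q_2^2$-fixed vectors and is therefore tempered for $SL_2(\Q_2)$ (see \cite{O}).

Call a continuous function of the process \emph{local} if it depends only on the hyperplanes in a compact set, and on $m$ only modulo a fixed power of $2$. The case $\mathsf S=SL_n$ shows that, for $F$ bounded and local, the $U_Q$-average of $F$ approaches $\E[F\,|\,M]$ in $L^2$, uniformly in $M$. Applying this to $F-F\circ k$ with $k\in K$, we find that almost every ergodic component of $\xi$ is $K$-invariant. Applying it to truncated counts, we find that all components have the same intensity in each colour.

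Next we verify (E). Let $F(\xi,x)$ be bounded, local and $K$-invariant, defined for $t_x=0$. Let $F_Q$ be its average over $\{h\in U_Q:h\cdot m_x=0\}$. Unfolding the sum over $x$ leads to the homogeneous space of the stabilizer of a vector. The elements $h$ act there as transvections in a Levi factor. By the uniform decay,
\begin{equation}\label{palm}
\E\sum_{t_x=0,\ |p_x|\le3}\big|F_Q(\xi,x)-c_F(M,p_x)\big|\longrightarrow0\qquad(Q\to\infty),
\end{equation}
uniformly in $T$. Here $c_F$ is the mean over that homogeneous space. By symmetry it depends only on $M$, $p_x$ and the colour, which we keep fixed.

Let $\chi$ be a bounded invariant function for the limit process. Choose $F$ within $\ve$ of $\chi$ in the norm appearing in \eqref{palm}. Then $F_Q$ is also within $\ve$ of $\chi$. So $F_Q$ is invariant up to $O(\ve)$ under the traceless form $a=\theta_1^2-\theta_2^2$, whose action does not change $M$. For large $Q$ and $T$, this gives
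\[
\E\int_{-2}^2\int_{\mathbb P}\big|c_F(M,p+a(\theta))-c_F(M,p)\big|\,d\theta\,dp=O(\ve).
\]
The density of $a(\theta)$ is bounded below near $0$. Thus $c_F(M,\cdot)$ is, in mean, within $O(\ve)$ of a constant on $[-1,1]$. By \eqref{palm}, with probability $1-O(\sqrt\ve)$ all values of $F_Q$ on hyperplanes of the given colour with $t=0$, $|p|\le1$ agree up to $O(\sqrt\ve)$.

Now let $T\to\infty$ and $\ve\to0$. Since $G$ can bring any two hyperplanes into this set, $\chi(\xi,\cdot)$ is almost surely constant on each colour. Apply this to the ergodic averages of a countable dense family of functions. It follows that almost every ergodic component satisfies (E).

By Theorem \ref{t2}, the points $p_x$ with $2^et_x=0$ form a Poisson process. The vectors of $\Delta$ that we omitted have intensity tending to $0$ as $R\to\infty$. Therefore, when $\Delta$ and $M$ are both random, $\{\lambda_j-M\}$ converges in law to the Poisson process of intensity one.

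Up to $O(H/T)$, the quantity $E_T(\Delta)$ is the mean over $M$ of the analogous frequency on $[M,M+H]$. As $T\to\infty$, that frequency converges in law to the one for the Poisson process. By ergodicity of the latter, it is close in $L^1$ to the right side of \eqref{main} when $H$ is large. This proves \eqref{main}.

Taking $r=1$, $k_1=0$ and using $\lambda_j\sim j$, we get
\[
\frac1N\sum_{j\le N}(\lambda_{j+1}-\lambda_j-s)_+\longrightarrow e^{-s}
\]
in probability. These functions of $s$ are convex, so their derivatives converge as well. This is \eqref{gaps}. \qed

\section{Proof of Theorem \ref{t2}}

Let $\Omega$ be the probability space of $\xi$, and suppose that the conclusion fails. For integrable fields $0\le u\le\frac12$, put
\[
\Pi_u=\prod_\mu\big(1-u(\mu)\big),\qquad I(u)=\pm\big(\E\,\Pi_u-e^{-\bar u}\big).
\]
The generating functional determines the law of a point process. So, with a suitable choice of sign, $I(u_*)>0$ for some $K$-invariant field of the form $u_*(\mu_x)=\varphi(p_x)1_{t_x\in\T_x}$.

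\subsection*{Step 1. A factor of finite growth}

\begin{lemma}\label{factor}
There is a $K$-invariant factor $\cA$ of finite growth such that $\cD(\cA)$ contains directions of $\xi$.
\end{lemma}

\begin{proof}
By separability, there are $K$-invariant factors $\cA_1\subset\cA_2\subset\cdots$ of finite growth such that $\cD_\infty=\bigcup\cD(\cA_j)$ contains $\cD(\cA)$ for every such factor $\cA$. Assume that $\cD_\infty$ contains no direction of $\xi$. We shall construct a $K$-invariant field, not supported on $\cD_\infty$, that lives on a factor of finite growth. This is a contradiction.

\emph{A fixed point.} With $\tilde v=v/(1-u)$, the derivatives of $I$ are
\begin{equation}\label{deriv}
I^{(k)}(u)(v_1,\dots,v_k)=\pm(-1)^k\Big(\E\,\Pi_u{\sum}^*\prod_i\tilde v_i(\mu_i)-e^{-\bar u}\prod_i\bar v_i\Big).
\end{equation}
By \eqref{prod}, they are bounded by $2\prod\|v_i\|_1$ for $k\le3$. We identify bounded functionals on $L^1(\cP)$ with bounded functions on $\cP$. By \eqref{riesz},
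\begin{equation}\label{grad}
I'(u)=-I(u)+y_u,\qquad\|y_u\|_2\le2+2\|u\|_2,
\end{equation}
where $y_u$ is a field on $\Omega$. This identity remains valid on every ergodic extension.

Fix $c>0$ so small that
\[
J(u)=I(u)-c\|u\|_1-\tfrac c2\|u\|_2^2
\]
is positive at $u_*$. Let $u_0$ nearly maximize $J$ among the $K$-invariant fields $0\le u\le\frac12$ that vanish on $\cD_\infty$. Then $I(u_0)>0$ and $J(u_*)/4\le\|u_0\|_1\le1/c$. The set $E=\{y_{u_0}>c/2\}\subset\cP$ has measure bounded in terms of $c$.

For given $\psi$, the function $\Phi(s)=\psi s-cs-cs^2/2$ attains its maximum over $[0,\frac12]$ at
\[
\sigma(\psi)=\min\big(\tfrac12,(\psi/c-1)_+\big).
\]
Take $\psi=I'(u_0)$, and let $v$ equal $\sigma(\psi)$ off $\cD_\infty$ and $0$ on $\cD_\infty$. Then $v$ is supported in $E$, and for $0\le t\le1$
\[
J\big(u_0+t(v-u_0)\big)\ge J(u_0)+t\int_\cP\big(\Phi(v)-\Phi(u_0)\big)-Ct^2 .
\]
The integrand is at least $\frac c2(v-u_0)^2$ on $E$, and at least $\frac c2u_0$ off $E$. So, given a small $\gamma>0$, we can choose $u_0$ with $\|v-u_0\|_1<\gamma/4$.

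Next choose $\cA=\cA_j$ with $j$ so large that the map
\[
\mathcal T(u)=1_{\mu\notin\cD(\cA)}\,\sigma\big(\Psi(u,u_0)\big),\qquad\Psi(u,u_0)=I'(u)+I''(u)(u_0-u,\cdot),
\]
satisfies $\|\mathcal T(u_0)-u_0\|_1\le\gamma/2$. The point of the second term in $\Psi$ is that
\begin{equation}\label{taylor}
\partial_u\Psi(u,u_0)=I'''(u)(u_0-u,\cdot,\cdot)\quad\text{has norm at most $2\|u_0-u\|_1$ from $L^1$ to $L^\infty$.}
\end{equation}
On the ball $\|u-u_0\|_1\le\gamma$, the field $\mathcal T(u)$ is therefore supported in $E$, and $\mathcal T$ is a $\frac12$-contraction once $\gamma$ is small. Let $u$ be its fixed point and put $f=\Sigma u$. Then $u$ is $K$-invariant and is not supported on $\cD_\infty$. By \eqref{grad} and \eqref{taylor}, the equation $u=\mathcal T(u)$ also holds on every ergodic extension.

It remains to show that $\cA$ and $f$ generate a factor of finite growth.

\emph{A gap.} We claim that there is $d_0>0$ with the following property.
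\begin{equation}\label{gap}
\begin{gathered}
\text{In an ergodic joining of copies of $\Omega$ that agree on $\cA$, suppose that}\\
\|u^i-u^j\|_2\to d\ \text{ as $i,j\to\infty$, $i\neq j$.\quad Then $d=0$ or $d\ge d_0$.}
\end{gathered}
\end{equation}
Suppose $d>0$. Put $v_k=u^{2k}-u^{2k-1}$ and $z_k=u_0^{2k}-u_0^{2k-1}$. The $v_k$ are asymptotically orthogonal, so they tend weakly to $0$. Fix one copy $u^\circ$ within $2d$ of all later ones. Since the supports have bounded measure, the $L^1$-distances are also $O(d)$. The function $\sigma$ is increasing and $\frac1c$-Lipschitz, so \eqref{taylor} gives
\begin{align*}
c\|v_k\|_2^2&\le\big\langle\Psi(u^{2k},u_0^{2k})-\Psi(u^{2k-1},u_0^{2k-1}),\,v_k\big\rangle\\
&=I''(u^\circ)(z_k,v_k)+O\big((\gamma+d)d^2\big).
\end{align*}

By \eqref{deriv}, the main term is $\pm\E[\Pi_{u^\circ}Z_k]$, where $Z_k=\sum^*\tilde z_k(\mu)\tilde v_k(\nu)$ and the tildes refer to $u^\circ$. By \eqref{prod}, the $Z_k$ are bounded in $L^2$. Moreover, every term in the expansion of $\E Z_kZ_l$ contains one of the factors
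\[
\E\,\Sigma\tilde v_k=\Big\langle v_k,\frac{u^\circ}{1-u^\circ}\Big\rangle,\qquad\langle\tilde v_k,\tilde v_l\rangle,\qquad\langle\tilde v_k,\tilde z_l\rangle .
\]
These tend to $0$ as $k\to\infty$ with $l$ fixed. Hence $Z_k\to0$ weakly, and $cd^2\le C(\gamma+d)d^2$. For small $\gamma$, this proves \eqref{gap}.

\emph{A packing bound.} We claim that there is $\ve_0>0$ such that, for each $\ve>0$, one can find $N$, $\ve'>0$ and an $\cA$-measurable $F$ for which the following holds when $Q$ is large and $L\ge L(Q)$.
\begin{equation}\label{pack}
\begin{gathered}
\text{A subset of $\Omega_Q$ of $d^f_{Q,L}$-diameter $\le\ve_0$ and $d^F_{Q,L}$-diameter $\le\ve'$}\\
\text{contains at most $N$ points that are $\ve$-separated for $d^f_{Q,L}$.}
\end{gathered}
\end{equation}
To apply Lemma \ref{ridge} to $u$, we pass to an extension. Choose for each direction of $u$ a random base point in $S$, with density proportional to the square of the profile. Label the resulting hyperplane by the recentred profile, an element of $L^2(S)$. The hyperplanes whose label has norm at least $1/k$ form a regular process with $K$-invariant direction intensity. We use the lemma for every $k$.

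If \eqref{pack} fails, there are infinitely many typical families $\omega^i$, at mutual $f$-distances in $[\ve,\ve_0]$, whose joint limit agrees on $\cA$. By Lemma \ref{ridge}, the distance $\|u^i-u^j\|_2$ in the ergodic component is a function $d_{ij}(b)$, and by \eqref{cov}
\[
\ve^2\le\int_\cB d_{ij}^2\le\ve_0^2 .
\]

These functions form a precompact subset of $L^2(\cB)$. Indeed, given a sequence of them, a diagonal choice produces a pair of typical families whose limit law is a weak limit of the corresponding laws. By \eqref{var}, the distance in the ergodic component is uniformly approximated by local averages, so its joint law with $b$ also converges. By Lemma \ref{ridge}, the limiting distance is again a function of $b$. This means strong convergence.

By Ramsey's theorem, we may therefore assume that $d_{ij}\to d$ in $L^2$ and almost everywhere. As just seen, $d$ is itself the distance function of a pair of typical families, with measures $\nu_\ell$. By \eqref{gap}, it takes values in $\{0\}\cup[d_0,\infty)$. So it vanishes outside a set $\cB'$ of measure at most $\ve_0^2/d_0^2$.

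Where $d(b)=0$, every hyperplane has a partner, and the displacement $\delta(b)$ carries one label to the other. For a nonzero label in $L^2(S)$, the displacements with this property form a coset of a finite subgroup of $\T$. By \eqref{delta}, if the property holds on two thirds of $\ell$, then it holds on all of $\ell$. By Lemma \ref{sections}, for almost every $b$ the two fields thus coincide outside a set of directions whose measure tends to $0$ with $\ve_0$. For small $\ve_0$ this gives $d<d_0$, so $d=0$ almost everywhere. This contradicts $\int d^2\ge\ve^2$, and \eqref{pack} follows.

\emph{Iteration.} First we cover the $\cA$-data at all scales at once. We may take $F$ Lipschitz along $W_0$. Suppose that $\omega$ is very close to a point $\omega_1$ for $d^F_{Q,2L}$. By the Hardy--Littlewood maximal inequality, for most $a\in B_L$ the points $a\omega$ and $a\omega_1$ are close for all $d^F_{Q,L'}$ with $L'\le L$. In $a\omega_1$ we may round $a$ to a fine grid. By stationarity, most of $\Omega$ is therefore covered by $L^{\kappa(\cA)+\dim W_0+1}$ sets that have $F$-diameter at most $\ve'$ at every scale $L'\le L$.

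There is $\eta>0$, independent of $Q$, such that on $\Omega_Q$ and for large $L$, $d^f_{Q,L}\le\ve_0/2$ implies $d^f_{Q,(1+\eta)L}\le\ve_0$. Start from a finite cover of $\Omega_Q$ at a fixed scale. Apply \eqref{pack} with $\ve=\ve_0/4$ at each step $L'\to(1+\eta)L'$, and once more at the end with an arbitrary $\ve$. The exponent obtained is at most
\[
\kappa(\cA)+\dim W_0+1+\frac{\log N(\ve_0/4)}{\log(1+\eta)},
\]
which does not depend on the accuracy. This proves Lemma \ref{factor}.
\end{proof}

Fix a smooth bump function $0\le\varphi\le1$. Let $v$ be the field $\varphi(p_x)1_{t_x=0}$ on one colour of $\xi$. By Lemma \ref{factor} and \eqref{cond}, the colour can be chosen so that $v_\cA\ne0$.

Every $\cA$-measurable $K\ltimes G$-invariant function $\chi$ on the directions of $v_\cA$ is constant. Indeed, by (E) it equals a constant $\chi_0$ on that colour. Then $v_\cA1_{\chi\ne\chi_0}$ is orthogonal to $v$, and so vanishes by \eqref{cond}.

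In particular, the nonzero profiles of $v_\cA$ all have the same integral, which is at most $\int\varphi$. To each of them we attach one hyperplane. Its real position is determined by the median of the profile. The values of $t$ that maximize the integral of the profile over $\R$ form a finite set. This set lies in a coset of a smallest finite subgroup of $\T$, whose order $2^j$ is constant. Multiplication by $2^j$ collapses the coset to a point, which determines the $\T$-position. The subgroup $U_{2^j}$ then acts trivially, and we identify $U/U_{2^j}$ with $U$.

By Lemma \ref{product}, we have obtained a nonempty regular process $\cE$. It is ergodic and $K$-invariant, satisfies (E) with a single colour, and has finite growth $\kappa$. The rest of the proof shows that no such process exists.

\subsection*{Step 2. A locally compact group}

From now on, $f=\sum_{x\in\cE}\varphi(p_x)1_{t_x=0}$. This function generates $\cE$. A \emph{copy} of $f$ is a function $y$ on an ergodic extension such that $(y\circ g)_{g\in G}$ has the same law as $(f\circ g)_{g\in G}$.

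\begin{lemma}\label{compact}
There is $r>0$ such that, for each $\ve>0$, the number of $\ve$-separated copies within $L^2$-distance $3r$ of $f$ is bounded uniformly over all ergodic extensions.
\end{lemma}

\begin{proof}
Choose $F_0,\ve_0$ with $\kappa(F_0,\ve_0)>\kappa-\frac13$. Choose $r$ so that, in any self-joining, $\|f-f'\|_2\le3r$ implies $\|F_0-F_0'\|_2\le\ve_0^2/100$.

If the assertion fails for some $\ve$, take $N=\lfloor L^{1/3}\rfloor$ separated copies. They define configurations $\omega^1,\dots,\omega^N$ coupled with $\omega$. By \eqref{var}, each event $d^f_{Q,L}(\omega^i,\omega^j)\le\ve/2$ with $i\ne j$ has probability $O(1/L)$. So with probability tending to one, none of them occurs.

Take an optimal cover for $(f,F_0)$ at an accuracy $\ve'$ much smaller than $\ve$ and $\ve_0$. With probability at least $1-\ve_0/2$, the point $\omega$ lies within $F_0$-distance $\ve_0/4$ of at least $N/2$ different cells. Keep each cell with probability $C/N$. The $\ve_0/4$-neighbourhoods of the cells kept then cover all but $\ve_0$ of the space. Hence $\kappa(F_0,\ve_0)\le\kappa-\frac13$, a contradiction.
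\end{proof}

In an ergodic extension, let $Y$ be the set of copies joined to $f$ by a chain of copies with steps shorter than $r$. Given a copy and an integer $k$, Lemma \ref{compact} lets us extend the system until the ball of radius $2r$ about that copy contains as many $\frac1k$-separated copies as possible. Do this for a countable dense set of copies and all $k$, iterate, and take an inverse limit. Then pass to the factor generated by $Y$. We obtain an ergodic system, now denoted $\Omega$, such that
\begin{equation}\label{sat}
\text{in any ergodic extension of $\Omega$, a copy at distance less than $r$ from $Y$ belongs to $Y$.}
\end{equation}

Let $\Gamma$ be the group of pairs $(\gamma,k)$, where $k\in K$ and $\gamma$ is an automorphism of the measure space $\Omega$ that preserves $Y$ and conjugates the action of $G$ according to $k$. It contains $W_0$, and $\tau$ is central in it. It acts isometrically on $Y$. By Lemma \ref{compact} and the Arzel\`a--Ascoli theorem, the set $\{\|f\circ\gamma-f\|_2\le r/2\}$ is compact. So $\Gamma$ is locally compact, and the stabilizer $\Gamma_f$ of $f$ is compact.

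Consider an ergodic joining of $\Omega$ with itself, or with a twist of itself by $k\in K$, in which $\|f-f'\|_2<r$. By \eqref{sat}, the two sets $Y$ coincide. Since they generate, \emph{the joining is the graph of an element of $\Gamma$.} Taking $f'=f$, we see that $\Gamma_f$ maps onto $K$. Decomposing the relatively independent joining over $\cE$, we see that every $\Gamma_f$-invariant function is a $K$-invariant function of $\cE$.

\subsection*{Step 3. Reduction to a vector space}

\begin{lemma}\label{stiff}
There are a geometry $(\Theta,W,d\mu)$ as in Section 2 and a nonempty regular process $\Lambda$, stationary and ergodic under $W\times U$ with direction intensity $d\mu$, having the following property. Let
\[
F=\sum_{x\in\Lambda}\varphi(p_x)1_{t_x=0}\,e_{c(x)},
\]
where the $e_c$ are orthonormal vectors indexed by the components of $\Theta$. Then every ergodic self-joining with $\|F-F'\|_2$ small enough is the graph of the translation by some $w\in W$, and $w\to0$ as $\|F-F'\|_2\to0$.
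\end{lemma}

\begin{proof}
Profiles are square-integrable, so the flow $\tau$ on $\cP=\cP(\Omega)$ is totally dissipative. Write $\cP=\cZ\times\R$. The group $\Gamma$ acts on fields, and hence, by \cite{Ma}, on points:
\[
\gamma(z,p)=\big(\gamma z,\ p+w_\gamma(z)\big).
\]
This action preserves the measure. A subset of $\cZ$ of finite measure, together with a choice of origin in each fibre, determines a hyperplane process. The process $\cE$ arises in this way from a set $\cZ_f$. By (E) and the end of Step 2, the compact group $\Gamma_f$ is ergodic on $\cZ_f$. So $\cZ_f$ is a single orbit, up to a null set.

Let $\Gamma_1\supset\Gamma_f$ be an open almost connected subgroup of $\Gamma$. By the Gleason--Yamabe theorem \cite{MZ}, it has arbitrarily small compact normal subgroups $\sN$ such that $\Gamma_1/\sN$ is a Lie group with finitely many components. A small $\sN$ acts trivially on $\mathbb P$.

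The quotient $\sN\backslash\Gamma_1\cZ_f$ is a homogeneous manifold with invariant volume. In it, the image of $\cZ_f$ is a compact orbit of positive volume, and hence a finite union of components. So the stabilizer $\Gamma_2\subset\Gamma_1$ of $\cZ_\Lambda=\sN\cZ_f$ is open. Let $C\supset\Gamma_f\sN$ be a maximal compact subgroup of $\Gamma_2$. It is transitive on $\cZ_\Lambda$. We choose the origins $C$-invariantly, extending those of $\cE$, so that $w_\gamma=0$ for $\gamma\in C$.

This defines a process $\Lambda\supset\cE$. The average of $f$ over $\sN$ is the sum of the field $\pi\varphi(p)1_{\cZ_\Lambda}$, where $\pi=|\cZ_f|/|\cZ_\Lambda|$. Hence $\pi\to1$ as $\sN$ shrinks. The number of members of $\Lambda$ sharing a given direction is $C$-invariant, so it is a constant $j$. At most one of them belongs to $\cE$, so $\pi\le1/j$. For small $\sN$ we get $j=1$, and $\Lambda$ is regular.

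We now describe the functions $w_\gamma$. Let $\mathfrak g$ and $\mathfrak k$ be the Lie algebras of $\Gamma_2/\sN$ and $C/\sN$, acting by vector fields on $(\sN\backslash\cZ_\Lambda)\times\R$. Write $w_X(z)$ for the $p$-component of $X$. Thus
\[
w_{[X,Y]}=Xw_Y-Yw_X,\qquad w_X=0\ \text{ for }X\in\mathfrak k .
\]
Let $\mathfrak h_z$ be the isotropy algebra of $(z,p)$, which does not depend on $p$. Let $\mathfrak g_0$ be the ideal of elements that normalize every $\mathfrak h_z$.

The map $z\mapsto\mathfrak h_z$ produces an invariant probability measure on a Grassmannian. A linear group preserving such a measure acts on its support through a subgroup of a compact group (Furstenberg's lemma; see \cite{D,Sh}). So $\mathfrak g/\mathfrak g_0$ is a compact Lie algebra. Its semisimple part lifts to a compact subgroup, and is therefore covered by $\mathfrak k$. Taking an invariant complement, we obtain
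\[
\mathfrak g=\mathfrak k+\mathfrak g_0+\mathfrak z,\qquad[\mathfrak k,\mathfrak z]=0 .
\]
For $X\in\mathfrak z$, the function $w_X$ is $\mathfrak k$-invariant and hence locally constant.

Let $\mathfrak m$ be the normalizer of $\mathfrak h_z$. By transitivity, $\mathfrak m=(\mathfrak k\cap\mathfrak m)+\R\partial_p+\mathfrak h_z$. So $[\mathfrak m,\mathfrak m]\subset\mathfrak k+\mathfrak h_z$. If $X,Y\in\mathfrak g_0$ and $Y'$ is the part of $Y$ in $\mathfrak k\cap\mathfrak m$, it follows that
\[
Yw_X(z)=Y'w_X(z)=w_{[Y',X]}(z)=0 .
\]
Thus $\mathfrak g_0$ annihilates $W_1=\{w_X:X\in\mathfrak g_0\}$, while $C$ and $\mathfrak z$ preserve $W_1$. Let $W'$ be the sum of $W_1$ and the locally constant functions. It is a finite-dimensional $\Gamma_2$-invariant space containing every $w_X$. So it contains $w_\gamma$ for every $\gamma\in\Gamma_2$, and in particular it contains $W_0$.

Let $\Theta$ be the image of $\cZ_\Lambda$ in $(W')^*$. It is an orbit of the compact group $C$. From now on we retain of each member of $\Lambda$ only $(\vt,m,p,t)$, with $\vt\in\Theta$. The $w\in W'$ for which $p\mapsto p+w(\vt)$ preserves the law of $\Lambda$ form a closed subgroup. Let $W$ be its identity component. It contains $W_0$. It also contains $W_1$, because $\exp X$ acts in exactly this way for $X\in\mathfrak g_0$. So $W$ embeds each component $\Theta_c$.

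The identity component of $C$ is transitive on $\Theta_c$ and fixes $m$. The stabilizer of $\Theta_c$ in $C$ maps onto an open subgroup of $SL_{n-1}(\Z_2)$. Hence the direction intensity has the required product form.

Finally, take an ergodic self-joining with $\|F-F'\|_2$ small. By Lemma \ref{product}(b), its $W_0\times U$-ergodic components have the same matching measure. Lift one of them to an ergodic self-joining of $\Omega$. If $\sN$ was chosen small enough in terms of $\Gamma_1$, then $\|f-f'\|_2$ is so small that the lift is the graph of some $\gamma\in\Gamma_1$.

This $\gamma$ permutes the components of $\sN\backslash\Gamma_1\cZ_f$ and maps most of $\cZ_\Lambda$ into itself. So $\gamma\in\Gamma_2$. It fixes most points of $\Theta$, and hence all of them, by analyticity. Thus $\Lambda'$ is obtained from $\Lambda$ by $p\mapsto p+w_\gamma(\vt)$. The function $w_\gamma\in W'$ is small in measure, hence in norm, and it preserves the law. So it lies in $W$.
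\end{proof}

\subsection*{Step 4. Shearing}

Take two typical families for $\Lambda$ with $d^F_{Q,L}\le\ve_1$, where $\ve_1$ is small. We determine their limit.

By Lemmas \ref{ridge} and \ref{stiff}, for $b$ outside a small set $\cB'$ the joining is the translation by a small vector $X(b)\in W$. Suppose that less than a third of $\ell$ lies in $\cB'$. Then $\nu_\ell$ has full mass, and its maps $\delta$ equal $(X(b)(\vt),0)$ on two thirds of $\ell$. By \eqref{delta}, they have $\delta_1=0$ and small real part on all of $\ell$. By Lemma \ref{sections}, $\|F-F'\|_2$ is then small for almost every $b$. So Lemma \ref{stiff} applies almost everywhere.

We obtain a bounded map $X:\cB\to W$ such that
\begin{equation}\label{feq}
X(a,h)(\vt)=\delta_0+\beta(a),\qquad\beta\in T_\vt\Theta,
\end{equation}
for almost all $(a,h)$ and $\mu$. Here $\delta_0$ and $\beta$ depend only on $\mu$, $a(\vt)$ and $h\cdot m$.

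Let $W_c$ be the space of restrictions of $W$ to $\Theta_c$. Let $V_c\subset\Z_2^{n-1}$ be the closed subgroup generated by the $m^\perp$, for $m$ in the support of the intensity over $\Theta_c$. It is open. By \eqref{feq}, the restriction of $X(a,h)$ to $\Theta_c$ depends on $h$ only modulo $V_c$.

We claim that \emph{$X$ is affine in $a$.} Fix $h$. By \eqref{feq}, in the sense of distributions,
\begin{equation}\label{pde}
\partial_w^2X(\cdot)(\vt)=0\ \text{ if }w(\vt)=0,\qquad\partial_wX(\cdot)(\vt)=0\ \text{ if }w(\vt)=0\text{ and }dw(\vt)=0 .
\end{equation}
These conditions hold for all $\vt$ by continuity, and they survive mollification in $a$. So we may assume that $X$ is smooth. At a given point $a$, the map $w\mapsto\partial_w^2X$ induces a quadratic map $\mathcal Q:W_c\to W_c$, and $\mathcal Q(w)$ vanishes wherever $w$ does.

Let $k=\dim W_c$. Choose a short analytic arc in $\Theta_c$ on which the Wronskian of a basis of $W_c$ does not vanish. The functions with $k-1$ simple zeros on this arc form a nonempty open subset of $W_c$, and each of them is determined up to a scalar by those zeros. Hence $\mathcal Q(w)$ is proportional to $w$ on an open set. It follows that $\mathcal Q(w)=\lambda(w)w$ for a linear form $\lambda$.

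By polarization, $2\partial_1\partial_wX=\lambda(w)+\lambda(1)w$ on $\Theta_c$. The second condition in \eqref{pde} now gives $\lambda(w)=0$ whenever $w$ has a double zero. Since $\Theta_c$ is a closed manifold, this applies to $w-\max w$ and to $w-\min w$. Therefore $\lambda=0$, which proves the claim.

So $X(a,h)=D_ha+w_h$. By \eqref{pde}, the linear vector field $D_h^*$ is tangent to each cone $\R_+\Theta_c$.

Consider the affine maps of $W$ whose linear parts preserve all these cones. They act on the real hyperplanes with normals in $\Theta_c$. Let $\mathcal G$ be the Lie group of families $(g_h)_{h\in\Z_2^{n-1}}$ of such maps for which, for every $c$, this action depends only on $h$ modulo $V_c$.

For large $Q$, a member of $\Lambda$ over $\Theta_c$ with $Qt=0$ meets $U_Q\cong(\Z/Q)^{n-1}$ inside a single coset of $V_c$. We call $c$ together with this coset its \emph{cell}. The group $\mathcal G$ acts on these hyperplanes cell by cell, leaving $m$ and $t$ unchanged. The element
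\[
a\mapsto\exp(D_h/L)\,a+w_h
\]
of $\mathcal G$, applied to the second configuration, removes the displacement $X$ in the limit.

The same argument applies if the second configuration has first been moved by some $g\in\mathcal G$ with linear part $1+o(1)$ and translation part $o(L)$. Indeed, each cell then behaves like a part of a typical family. All hyperplanes near a given $h$ are moved by the same map $g_h$, so the limit law is unchanged. Thus the last part of Lemma \ref{ridge} applies.

By compactness, we arrive at the following statement. Given $\ve_2>0$, for all large $Q$ there are $L_1$ and $\eta>0$ with this property. Let $\Lambda,\Lambda'\in\Omega_Q$ and $L\ge L_1$. Let $g\in\mathcal G$ have linear part within $\eta$ of the identity and translation part at most $\eta L$, and suppose that $d^F_{Q,L}(\Lambda,g\Lambda')\le\ve_1$. Then there is $g_1\in\mathcal G$, with linear part $1+O(1/L)$ and translation part $O(1)$, such that
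\begin{enumerate}
\item[(i)] $d^F_{Q,L}(\Lambda,g_1g\Lambda')\le\ve_2$;
\item[(ii)] with at most $\ve_2LQ$ exceptions, each member of $\Lambda$ that meets $B_{L/2}\times U_Q$ has a partner in the same cell of $g_1g\Lambda'$ with $|\vt-\vt'|\le1/L$ and $|p-p'|\le1$.
\end{enumerate}

Take $\ve_2\le\ve_1/2$. Then (i) restores the hypothesis at the scale $(1+\eta_1)L$, for a fixed $\eta_1>0$. We can therefore iterate, starting from a large scale $L_0$. The linear parts accumulate to $1+O(1/L_0)$, and the translation parts to $O(\log L)$.

Choose a set $\Omega'\subset\Omega_Q$ of positive measure and of $d^F_{Q,L_0}$-diameter at most $\ve_1$, and fix $\Lambda'\in\Omega'$. We have shown that
\begin{equation}\label{orbit}
\begin{gathered}
\text{for every $L=(1+\eta_1)^jL_0$, each $\Lambda\in\Omega'$ matches some $g\Lambda'$ as in (ii),}\\
\text{where $g$ has linear part near the identity and translation part $O(\log L)$.}
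\end{gathered}
\end{equation}

\subsection*{Step 5. Counting}

Fix a cell over $\Theta_c$, and put $e=\dim\Theta_c$, $k=\dim W_c$. Then $e\ge n-1\ge2$. Also $k\ge e+2$, since a closed $e$-manifold does not embed in an affine space of dimension $e$.

Let $d$ be the dimension of the group of linear maps of $W_c^*$ that preserve $\R_+\Theta_c$. The orbit of the function $1$ has dimension at most $k$. Its stabilizer preserves $\Theta_c$, so it is a compact group acting faithfully on a connected $e$-manifold. Therefore
\begin{equation}\label{dim}
d\le k+\tfrac12e(e+1)<ke .
\end{equation}

Choose small caps $I_1,\dots,I_k\subset\Theta_c$ as in Lemma \ref{product}(c). For $\Lambda\in\Omega_Q$, each cap carries at least $c_0LQ$ hyperplanes of the cell that meet $B_{L/2}\times U_Q$, where $c_0>0$ does not depend on $Q$. Take $\ve_2<c_0/2$ in Step 4. The constants below may depend on $Q$.

The maps occurring in \eqref{orbit}, restricted to the cell, have a net of size $O(L^d\log^kL)$, with accuracy $1/L$ in the linear part and $1$ in the translation part. For $g$ in this net, consider the $O(L)$ members of the cell of $g\Lambda'$ with $|p|\lesssim L$. Let $E_g\subset\Theta_c\times\R$ be the union of boxes around them, of size $C/L$ in $\vt$ and $C$ in $p$. Then $|E_g|=O(L^{1-e})$.

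Let $N_i$ be the number of members of $\Lambda$ with $Qt=0$, $\vt\in I_i$ and $(\vt,p)\in E_g$. By Lemma \ref{product}(c),
\[
\E\,N_1\cdots N_k=O\big(L^{k(1-e)}\big).
\]
So the probability that $N_i\ge c_0L/2$ for all $i$ is $O(L^{-ke})$. By \eqref{orbit}, every $\Lambda\in\Omega'$ has this property for some $g$ in the net. Hence
\[
P(\Omega')=O\big(L^{d-ke}\log^kL\big),
\]
which tends to $0$ by \eqref{dim}. This contradicts $P(\Omega')>0$ and completes the proof of Theorem \ref{t2}. \qed

\end{document}
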